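# Random Cayley graphs of the symmetric group are expanders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a bounded number of uniformly random permutations generate an expander Cayley graph of $A_n$ or $S_n$ with probability tending to 1. Hence the diameter and mixing time have the optimal order $n\log n$. We also show that, for every finite group, the order of the group in the Alon–Roichman theorem can be replaced by its number of conjugacy classes.

## 1. Introduction

Choose $k$ independent uniform elements of a finite group $G$. The resulting Cayley graph is well understood when $k\ge C\log|G|$. It is an expander, by Alon and Roichman [1]. If also $k=|G|^{o(1)}$, its random walk has cutoff, by Zhu's recent proof [19] of the Aldous–Diaconis conjecture.

For $k\ll\log|G|$, much less is known. Hermon and Olesker-Taylor [11] analysed this range for the unitriangular groups $U_{p,d}$. They expected groups far from abelian to mix faster, and conjectured that $U_{p,d}$ expands once $k$ has order $d\log p$.

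The central open case is the symmetric group with $k$ bounded. Whether these Cayley graphs are expanders is recorded as open in [6, §1.1], [9, §1.4] and, for $k=2$, [16, Question 4.3]. The best previous results known to me are the following.

- Order $n\log n$ random generators give an expander [1].
- Certain specially constructed generating sets of bounded size give expanders (Kassabov [12]).
- Two random generators give spectral gap at least $n^{-3}(\log n)^{-C}$, diameter at most $n^2(\log n)^C$, and mixing time at most $n^3(\log n)^C$ (Helfgott, Seress and Zuk [10]).
- Boundedly many random permutations expand on $j$-tuples for fixed $j$ [8]. They have a nearly optimal gap for $j\le n^{1/20-\varepsilon}$ (Cassidy [6]). The Cayley graph is the case $j=n$.
- Random pairs expand in simple groups of Lie type of *bounded* rank [3, 4].

Below, "whp" means with probability tending to 1 as the order of the group grows.

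**Theorem 1.** *There are absolute constants $k_0$ and $b>0$ with the following property. Let $k\ge k_0$, and let $s_1,\dots,s_k$ be independent and uniform in $S_n$, or in $A_n$. Then whp*
$$\frac1k\sum_{i=1}^k\|s_iv-v\|^2\ge b\|v\|^2$$
*for every vector $v$ in every irreducible unitary representation of $S_n$ of dimension greater than 1.*

Only the trivial and sign representations are excluded. So, for fixed $k\ge k_0$, whp the $s_i$ generate $A_n$ or $S_n$, and the Cayley graph of that group is an expander. Its diameter and lazy mixing time are therefore $\Theta(n\log n)$, the lower bounds following by counting. The proof does not give $k_0=2$, the optimal gap, or cutoff.

Our second result applies to all finite groups.

**Theorem 2.** *For each $\varepsilon>0$ there is $C_\varepsilon$ such that the simple random walk generated by $k$ uniform elements of $G$ whp has all nontrivial eigenvalues in $[-\varepsilon,\varepsilon]$, in each of these cases:*

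1. *$G$ is any finite group, with $\kappa$ conjugacy classes, and $k\ge C_\varepsilon\log\kappa$;*
2. *$G=U_{p,d}$ and $k\ge C_\varepsilon d\log p$.*

Part 1 would have followed from a conjecture of Wigderson, but that conjecture was disproved in [15]. Part 2 proves [11, Conjecture 5] for all $p$ and $d$, provided the implied constant there is large enough.

**Outline.** We show that two random words rarely agree on a random $j$-tuple. Otherwise there is a small, almost invariant set of tuples, which we call a trap.

Revealing the generators one value at a time excludes traps for $j\le n^{0.95}$ (§4). For larger $j$ that method runs out of randomness. The main new step (§5) shows that two generating tuples differing by an involution on about $\sqrt n$ points *cannot both* have small traps. So small traps are rare. Section 6 amplifies this to the required strength, and §7 proves Theorem 2.

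The overall plan follows Bourgain and Gamburd [3]. Our restricted collision counts are in the spirit of the modified $L_2$ calculation of [11]. The exposure method goes back to Broder and Shamir [5].

Throughout §§2–6, $n$ is large, and positive constants $c,C$ do not depend on $n$ or $j$.

## 2. Reduction to a collision estimate

Let $\Omega=\{1,\dots,n\}$, and let $\Omega_j$ be the set of ordered $j$-tuples of distinct points. Write $[x]$ for the set of entries of $x\in\Omega_j$.

The *letters* of $S=(s_1,\dots,s_k)$ are the $2k$ symbols $s_i^{\pm1}$. A step of the *lazy walk* applies the identity with probability $3/4$, and otherwise a uniform letter. In a unitary representation, its operator $P$ has spectrum in $[1/2,1]$, and
$$\mathcal E(v):=\sum_i\|s_iv-v\|^2=8k\langle v,(1-P)v\rangle .$$

Let $Y,Y'$ be independent lazy walks of length $t$. Let $F$ be the number of points at which they agree, and let $x$ be uniform in $\Omega_j$. Put
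$$q_j(t)=\mathbb P(Yx=Y'x)=\frac{\mathbb E\binom Fj}{\binom nj}=\frac{\operatorname{tr}\big(P^{2t}\mid\ell^2(\Omega_j)\big)}{|\Omega_j|}.$$
This is non-increasing in $j$ and $t$. It also bounds the collision probability for walks whose lengths are random and at least $t$.

Call $h_j=h(n,j)$ **attainable at size $j$**, on a given range of $j$, if there are constants $k,C$ such that a uniform $k$-tuple in $S_n$ whp satisfies
$$q_j(\lceil Ch\rceil)\le e^{-h}\qquad\text{for all $j$ in the range and all }1\le h\le h_j .$$
Adding boundedly many generators changes only $C$. This follows from the min–max principle and the inequalities $e^{-2(1-\lambda)}\le\lambda\le e^{-(1-\lambda)}$ on $[1/2,1]$. So boundedly many attainability statements can be combined.

**Theorem 3.** *For some $c>0$, the function $cj\log n$ is attainable for $1\le j\le n$.*

To deduce Theorem 1 we use two published facts about irreducible characters $\chi$ of $S_n$.

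- If $u$ has at most $f$ fixed points, where $f\ge1$, then uniformly $|\chi(u)|\le\chi(1)^{1-\log(n/f)/(2\log n)+o(1)}$ (Larsen and Shalev [13, Theorem 1.3]).
- For fixed $a>0$, $\sum_{\chi(1)>1}\chi(1)^{-a}\to0$ (Liebeck and Shalev [14]).

**Proposition 2.1.** *Let $J\le n$ be a positive integer and $a\in(0,1)$ a constant. Suppose $aj\log n$ is attainable for $j\le J$. Then, for some constants $k$ and $b>0$, whp $\mathcal E(v)\ge b\|v\|^2$ in every irreducible representation of dimension $1<D\le n^J$.*

*Proof.* Recall that $D\ge n-1$. Take $j=\lceil\log D/(8\log n)\rceil\le J$, and $t=O(\log D)$ with $q_j(t)\le n^{-aj}$. With $f=\max(n^{1-a/2},2j)$,
$$\mathbb P(F\ge f)\le n^{-aj}(2n/f)^j\le D^{-a/32}.$$

Let $u=Y^{-1}Y'$, which has $F$ fixed points. If $F\le n^{1-a/2}$, then $|\chi(u)|\le D^{1-c}$.

If $n^{1-a/2}<F<2j$, then $n^F\le\sqrt D$ and $F\le n/2$. Restrict $\chi$ to the symmetric group on the support of $u$. By the branching rule there are at most $n^F$ irreducible constituents $\psi$, and each satisfies $|\psi(u)|\le\psi(1)^{2/3}$. Hölder's inequality gives $|\chi(u)|\le D^{5/6}$.

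Thus $\operatorname{tr}P^{2t}=\mathbb E\chi(u)\le D^{1-c}$. Since $t=O(\log D)$, there is a constant $b\in(0,1)$ such that $\mathcal E$ has at most $\alpha D$ eigenvalues below $b$, where $\alpha=D^{-c/2}$.

Let $\Pi$ project onto the corresponding eigenvectors, and add a uniform generator $z$. By Schur's lemma,
$$\mathbb E\|\Pi z\Pi\|_{\rm HS}^2=(\operatorname{tr}\Pi)^2/D\le\alpha^2D .$$
So, except with probability $4\sqrt\alpha$, we have $\|\Pi z\Pi v\|\le\|v\|/2$ on a subspace of codimension at most $\alpha^{3/2}D$.

A unit vector with $\mathcal E(v)+\|zv-v\|^2<b/1000$ satisfies $\|\Pi z\Pi v-v\|\le3/\sqrt{1000}$, so it is not in that subspace. By min–max, the new generator therefore replaces $(b,\alpha)$ by $(b/1000,\alpha^{3/2})$.

After boundedly many repetitions $\alpha<1/D$. The failure probability is $O(D^{-c/4})$, and its sum over all these representations tends to zero. ∎

*Proof of Theorem 1, given Theorem 3.* Take $J=n$ to obtain the result for some $k_0$. Conditioning these generators to be even multiplies the failure probability by at most $2^{k_0}$. For larger $k$, form $\lfloor k/k_0\rfloor$ disjoint groups of $k_0$ generators. By Markov's inequality, whp at least half of the groups satisfy the bound. ∎

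## 3. Traps and confined walks

Suppose the letters act on a finite set $X$. Let $A$ be a random nonempty subset of $X$, and let $\xi$ be uniform in $A$. Call $A$ **$\varepsilon$-closed** if
$$\sum_{\text{letters }g}\mathbb P(g\xi\notin A)\le\varepsilon .$$
An **$(\varepsilon,h)$-trap** in $\Omega_j$ is an $\varepsilon$-closed random set such that $|A|\le e^h$ always, and $\mathbb P(\xi=x)\le e^h/|\Omega_j|$ for every $x$. In these definitions the generators are fixed.

The first lemma is a local Cheeger argument of a familiar kind.

**Lemma 3.1.** *If a $k$-tuple has no $(\varepsilon,h)$-trap in $\Omega_j$, then $q_j(t)\le\max(e^{-\gamma t},4e^{-h})$ for all $t$, where $\gamma=(\varepsilon/8k)^2$.*

*Proof.* Suppose $q=q_j(t)\ge4e^{-h}$ and $q_j(t+1)\ge(1-\gamma)q$. It suffices to construct a trap.

Put $f(a,x)=P^t(a,x)$, with letters acting on the second variable. Then $\|f\|^2=q|\Omega_j|$ and $\langle f,Pf\rangle\ge\|Pf\|^2\ge(1-\gamma)\|f\|^2$.

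Let $\varphi=(f-q/4)_+$. Since $\varphi^2\ge f^2-qf/2$, we have $\|\varphi\|^2\ge\|f\|^2/2$. Truncation reduces differences, so the average of $\|g\varphi-\varphi\|^2$ over letters is at most $16\gamma\|\varphi\|^2$.

For $r>0$ let $A_{a,r}=\{x:\varphi(a,x)^2>r\}$. Choose $(a,r)$ with density proportional to $|A_{a,r}|$, and set $A=A_{a,r}$. Then $|A|\le4/q$, and
$$\mathbb P(\xi=x)=\frac{\sum_a\varphi(a,x)^2}{\|\varphi\|^2}\le\frac2{q|\Omega_j|},\qquad
\mathbb P(g\xi\notin A)=\frac{\|g\varphi^2-\varphi^2\|_1}{2\|\varphi\|^2}\le\frac{\|g\varphi-\varphi\|}{\|\varphi\|}.$$
The last quantities sum to at most $8k\sqrt\gamma=\varepsilon$. ∎

In each application we fix an *old* tuple $S$, of bounded length $k$, having all the properties established so far. We add boundedly many *new* generators and exclude $(\varepsilon,h)$-traps, where $h\to\infty$. Lemma 3.1 then makes $h/2$ attainable. The constant $\varepsilon$ is always chosen last.

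### Runs

Let $A$ be $\varepsilon$-closed for the old and new letters together. A **run** with parameters $\ell,m$ starts at $\xi$. It consists of $m+1$ blocks separated by $m$ special steps.

- The block lengths are independent, with $\mathbb P(L=\ell+a)=\ell^{-1}(1-\ell^{-1})^a$ for $a\ge0$.
- Each step of a block proposes a lazy step of $S$. It is replaced by the identity if it would leave $A$.
- Each special step applies a new letter or the identity. It has at most five possible outcomes, specified in advance.

Our rules for special steps always keep the state uniform on $A$, conditionally on $A$ and the block lengths. The *standard rule for $z$* proposes $z$ or $z^{-1}$ with equal probability, and executes the proposal if it stays in $A$.

The *word* $W$ of a run lists the steps actually made, including identities and block boundaries. Let $Q$ be the *free law* on words: the blocks are unconfined, and the special outcomes are independent and uniform.

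**Lemma 3.2.** *There is an event $\mathcal G$, of probability at least $0.999$, such that for every word $w$*
$$\mathbb P(W=w,\ \mathcal G\mid A,\xi)\le\Lambda\,Q(w),\qquad\Lambda=5^me^{4000\varepsilon\ell m}.$$

*Proof.* Let $\partial(x)$ count the old letters taking $x$ out of $A$. Relative to $Q$, a block step from $x$ has likelihood ratio at most $e^{\partial(x)}$, and a special step has ratio at most 5. By stationarity, the sum of $\partial$ over all block steps has mean at most $4\varepsilon\ell m$. Apply Markov's inequality. ∎

**Lemma 3.3.** *Let $A$ be an $(\varepsilon,h)$-trap. Let $R(x,w)$ take at most $N$ values, and suppose $\mathbb P(R(\xi,W)\in\mathcal R)\ge0.9$. For $x$ uniform in $\Omega_j$ and $W,W'$ independent with law $Q$,*
$$\mathrm{Col}:=\mathbb P\big(Wx=W'x,\ R(x,W)=R(x,W')\in\mathcal R\big)\ge\frac1{2Ne^{2h}\Lambda^2}.$$

*Proof.* Take two independent runs from the same $(A,\xi)$. By Cauchy–Schwarz, with probability at least $0.899^2/(Ne^h)$ both satisfy $\mathcal G$, have the same endpoint, and have the same value of $R$, lying in $\mathcal R$. Now use Lemma 3.2 and the bound on the law of $\xi$. ∎

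The quantity Col depends on the generators but not on the trap. So a small upper bound on its mean over the new generators excludes all traps, by Markov's inequality.

For a probability measure $\mu$ on $X$, define its **defect** by
$$\operatorname{def}(\mu)=\sum_{\text{old letters }g}\|g\mu-\mu\|_1 .$$
It does not increase under equivariant maps, including randomised ones. The next lemma uses the standard principle that slow entropy growth forces almost invariance.

**Lemma 3.4.** *Suppose the special steps have doubly stochastic kernels on $A$. At each special step, record a function of the preceding state and the outcome, taking at most $e^I$ values. Let $\mu_i$ be the law of the state just before special step $i$, given $A$, the first $i$ block lengths and the first $i-1$ records. Then*
$$\frac1m\sum_{i=1}^m\mathbb E\operatorname{def}(\mu_i)\le2\varepsilon+40k\sqrt{I/\ell}.$$

*Proof.* The kernel $\Gamma$ of a block step is symmetric, with $\Gamma(x,x)\ge3/4$. If $\mu'=\mu\Gamma$, the entropy gain $D=\operatorname{Ent}\mu'-\operatorname{Ent}\mu$ equals the relative entropy of $\mu(x)\Gamma(x,y)$ with respect to $\mu'(y)\Gamma(x,y)$. Pinsker's inequality gives
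$$\sum_{x,y}\Gamma(x,y)|\mu(x)-\mu'(y)|\le\sqrt{2D}.$$
The diagonal terms give $\|\mu-\mu'\|_1\le\frac43\sqrt{2D}$. Hence $\sum\Gamma(x,y)|\mu'(x)-\mu'(y)|\le5\sqrt D$, and so
$$\operatorname{def}(\mu')\le40k\sqrt D+2\sum_x\mu'(x)\partial(x).\tag{1}$$

Follow the conditional entropy of the state, given $A$ and the lengths and records so far. It starts at its maximum, $\mathbb E\log|A|$. Each special step and its record lower it by at most $I$. Thus the expected total gain in the first $m$ blocks is at most $mI$.

Given this information at the start of a block, the successive gains $D_1,D_2,\dots$ do not depend on its length $L$. Since $\mathbb P(L=a)\le\mathbb P(L\ge a)/\ell$, we have $\mathbb ED_L\le\mathbb E(D_1+\dots+D_L)/\ell$. Apply (1) to the last step of each block, and use Cauchy–Schwarz. ∎

## 4. Short tuples

From now on $\delta=j/n$.

**Proposition 4.1.** *Consider a range of $j$ on which $\delta\le(\log n)^{-1/2}$. If $h_0=\max(1000,\delta^{1/5}j)$ is attainable at size $\lceil j/2\rceil$, then $cj\log(1/\delta)$ is attainable at size $j$.*

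*Proof.* Put $H=j\log(1/\delta)$ and $m=\lceil H/h_0\rceil$. Choose $\ell=\lceil Ch_0\rceil$ so that $q_{\lceil j/2\rceil}(\ell)\le e^{-h_0}$. Then
$$m\le H/900,\qquad \ell m=O(H),\qquad 20m^2\delta\le\sqrt\delta .$$
Add two generators $z_1,z_2$, and suppose $A$ is an $(\varepsilon,H/100)$-trap.

*A non-backtracking rule.* Form the multigraph on $A$ whose half-edges are the pairs $(x,g)$ with $g$ a new letter and $gx\in A$. Pair $(x,g)$ with $(gx,g^{-1})$. Let $B$ be the number of missing half-edges among the $4|A|$ possible ones.

Repeatedly delete vertices of degree at most 1, leaving the *core*. Deleting $u$ vertices removes at most $2u$ half-edges, and at least $4u-B$. So $2u\le B$, and at most $2B$ pairs $(x,g)$ lie outside the core.

Give the run a memory letter $e$, initially uniform among the four new letters and unchanged during blocks. At a special step, do nothing if $(x,e^{-1})$ is outside the core. Otherwise choose a uniform core half-edge $(x,g)$ with $g\ne e^{-1}$, and move from $(x,e)$ to $(gx,g)$.

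This rule is doubly stochastic on pairs $(x,e)$. It does nothing with probability at most $\varepsilon/2$, and the new letters it executes form a reduced word.

Let $R$ list the special outcomes. Let $\mathcal R$ require that their non-identity letters form a reduced word of length at least $m/2$. For small $\varepsilon$, Lemma 3.3 gives $\mathrm{Col}\ge e^{-H/10}$.

*The mean of* Col. Fix outcomes in $\mathcal R$ and fix the blocks. Write
$$W=Y_pg_p\cdots Y_1g_1Y_0,\qquad W'=Y'_pg_p\cdots Y'_1g_1Y'_0,\qquad p\ge m/2 .$$
Let $\alpha_i$ be the proportion of points at which $Y_i$ and $Y_i'$ agree.

Reveal the entries of $x$ one at a time. For each entry, follow its two trajectories simultaneously, revealing values of $z_1,z_2$ as needed. At most $2mj$ values are ever revealed. Say that the entry has an *accident* if either of the following happens:

- on reaching some $g_i$, one of its trajectories needs a value that was already revealed;
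- its trajectories are apart before some $g_i$, but together after $Y_i,Y_i'$.

Until the first accident, each new position is uniform on at least $n-2mj$ points. Since $g_{i+1}\ne g_i^{-1}$, the set on which $g_{i+1}$ is known does not depend on the outputs of $g_i$ just revealed. So, given the earlier entries and their trajectories, an accident has probability at most $10m^2\delta$.

Without an accident, the trajectories end together only if they are always together. The common output of each $g_i$ must then be a point where $Y_i,Y_i'$ agree. This has probability at most $\prod_{i=1}^p\alpha_i/(1-2m\delta)^p\le2\prod_{i=1}^p\alpha_i$. Therefore
$$\mathbb P_{z_1,z_2,x}(Wx=W'x)\le\Big(2\prod_{i=1}^p\alpha_i+10m^2\delta\Big)^j\le4^j\prod_{i=1}^p\alpha_i^j+\delta^{j/2}.$$

Now average over the blocks. The $\alpha_i$ are independent. Also, $j$ independent uniform points take fewer than $\lceil j/2\rceil$ values with probability at most $(4\delta)^{j/2}$. Hence
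$$\mathbb E\alpha_i^j\le q_{\lceil j/2\rceil}(\ell)+(4\delta)^{j/2}\le e^{-h_0/2}.$$
It follows that $\mathbb E\,\mathrm{Col}\le4^je^{-H/4}+e^{-H/2}\le e^{-H/5}$. A trap therefore exists with probability at most $e^{-H/10}\le(\log n)^{-j/20}$. The sum over $j$ tends to zero. ∎

**Corollary 4.2.** *The function $cj\log n$ is attainable for $j\le n^{0.95}$.*

*Proof.* A bounded number of random permutations whp has a constant spectral gap on $\Omega$ [5, 8]. This gives the case $j=1$.

Suppose the assertion holds for $j\le n^a$, where $0\le a\le0.94$. For $j\le n^{a+0.01}$ we have $\delta^{1/5}j\le n^{-0.01}j\le n^a$. Monotonicity in the size supplies the hypothesis of Proposition 4.1, which extends the assertion to these $j$. Repeat 95 times. ∎

The representation $\ell^2(\Omega_i)$, for $i\le n-2$, contains the trivial representation once and does not contain the sign. By Proposition 2.1, we may therefore assume from now on that the old tuple has the following property.

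> **(E)** For a constant $b>0$, the lazy walk has spectral gap at least $b$ on $\Omega_i$ for every $i\le n^{2/3}$.

A spectral gap gives edge expansion. Applying this to the level sets of a measure $\mu$ on $\Omega_i$, above and below its median, gives
$$\|\mu-\mathrm{uniform}\|_1\le C\operatorname{def}(\mu)\qquad(i\le n^{2/3}).\tag{2}$$

**Lemma 4.3.** *Assume (E). Let $V\subset\Omega$ be a random set of fixed size $v$, whose law has defect $\eta$. Fix $B\subset\Omega$ with $|B|\ge n^{2/5}$. Except with probability $C\eta+o(1)$,*
$$|V\cap B|\le2\max(v,n^{2/3})\,|B|/n,$$
*and, if $v\ge n^{2/3}$, also $|V\cap B|\ge v|B|/(2n)$. The $o(1)$ is uniform.*

*Proof.* Let $i=\lfloor n^{2/3}\rfloor$. If $v<i$, first enlarge $V$ to size $i$ with uniform points. Sample a uniform ordered $i$-tuple from $V$. By (2), its law is within $C\eta$ of uniform on $\Omega_i$.

Since $i|B|/n\to\infty$, the proportion of the sample lying in $B$ belongs to $[0.9,1.1]\cdot|B|/n$, except with probability $C\eta+o(1)$. Conditionally on a set $V$ whose own proportion is outside $[1/2,2]\cdot|B|/n$, this event has probability $o(1)$, by Chebyshev's inequality. ∎

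## 5. Neighbouring generators cannot both have traps

Put $\nu=4\lfloor\sqrt n/4\rfloor$. Call permutations $z,z'$ *neighbours* if $z^{-1}z'$ is an involution moving exactly $\nu$ points.

**Proposition 5.1.** *Let $S$ satisfy (E). There are $c,\varepsilon>0$, depending only on $k$ and $b$, with the following property. Let $n^{0.94}\le j\le n$ and*
$$H=\max\big(j,\ j^2n^{-1}\log n\big).$$
*If $z,z'$ are neighbours, then $Z=(S,z)$ and $Z'=(S,z')$ do not both have an $(\varepsilon,cH)$-trap in $\Omega_j$.*

*Proof.* Suppose they have traps $A,A'$, which we take independent. Write $h=cH$. We drive two tuples $y,y'$ by the same word, evaluated at $Z$ and at $Z'$ respectively. We show that the pattern of coincidences between them is too unpredictable for the traps to exist.

**Set-up.** There are two cases.

- *Case 1: $j\ge n/\log n$.* Put $j_*=j$. The state is $(y,y')\in\mathbf A=A\times A'$.
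- *Case 2: $j<n/\log n$.* Put $j_*=\lfloor\sqrt{jn/\log n}\rfloor$. The state is $(x,x',y,y')\in\mathbf A=A\times A'\times\Omega_{j_*}\times\Omega_{j_*}$.

Letters act through $Z$ on unprimed coordinates and through $Z'$ on primed ones. The set $\mathbf A$ is $2\varepsilon$-closed. In the stationary law, $y$ and $y'$ are independent and have defect $O(\varepsilon)$.

Let $K$ be a large constant, and set
$$\theta=j_*/n,\quad\beta=10^{-6},\quad r=\theta^2\nu,\quad m=\lfloor\beta n/\nu\rfloor,\quad\ell=\lceil Kr\log n\rceil .$$
Then $\theta\ge n^{-1/30}$ and $rm\log n\sim\beta H$.

Define the matching
$$M=\{(l,l'):y_l=y'_{l'}\}.$$
Old letters leave $M$ unchanged. Let $g=z^{\pm1}$, and let $g'=z'^{\pm1}$ have the same sign. Then $\sigma=g^{-1}g'$ is an involution with support $\Sigma$ of size $\nu$. Applying this letter has two effects:

- it *destroys* the pairs with $y_l=y'_{l'}\in\Sigma$;
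- it *creates* the pairs with $y'_{l'}\in\Sigma$ and $y_l=\sigma y'_{l'}$.

Use the standard rule for special steps, but also reject the proposal unless the numbers of created and destroyed pairs both lie in $[r/4,4r]$. Reversing a move exchanges these numbers, so the kernel is symmetric.

**Claim.** *Consider a list of at most $n^{rm/200}$ matchings, depending on $\mathbf A$, the initial state and independent randomness. With probability at least $0.9$, every $M^*$ in the list satisfies $|M_{\rm final}\setminus M^*|>rm/100$.*

*Step 1: most special steps are executed.* Apply Lemma 4.3 to $[y']$ and $\Sigma$. Except with probability $O(\varepsilon)+o(1)$, the set $B=[y']\cap\Sigma$ has size in $[\theta\nu/2,2\theta\nu]$. By independence, we may then apply the lemma to $[y]$ and each of $B$ and $\sigma B$. So a special step is rejected with probability $O(\varepsilon)+o(1)$.

*Step 2: most created pairs survive.* Record the outcome of each special step and the pairs it creates and destroys. We may take $I=20r\log n$ in Lemma 3.4. The average expected defect is then $O(\varepsilon+K^{-1/2})$.

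Call a current pair *young* if it was created during the run. The records determine the young pairs, and there are at most $4rm\le4\beta\theta^2n$ of them. Apply Lemma 4.3, conditionally as in Lemma 3.4, to the set of their positions and to $\Sigma$. Step $i$ destroys at most $8\beta r$ young pairs, except with probability $C\operatorname{def}(\mu_i)+o(1)$. It never destroys more than $4r$.

So the expected number of destructions of young pairs is at most
$$\big(8\beta+O(\varepsilon+K^{-1/2})+o(1)\big)\,rm .$$
Take $K$ large and $\varepsilon$ small. With probability at least $0.99$, at least $3m/4$ special steps are executed, and there are at most $rm/100$ destructions of young pairs.

On this event, suppose $|M_{\rm final}\setminus M^*|\le rm/100$. Every created pair is later destroyed or survives, so at most $rm/50$ creations lie outside $M^*$. Each executed step creates at least $r/4$ pairs. Hence
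$$\text{at least $m/2$ special steps each create at least $r/8$ pairs of $M^*$.}\tag{3}$$

*Step 3: (3) is very unlikely for a given $M^*$.* Work under $Q$, and condition on the word before some block and on the special letter following that block. Put $p=\lfloor r/16\rfloor$.

Each transposition of $\sigma$ accounts for at most two created pairs. So if $r/8$ pairs of $M^*$ are created, then $p$ of them occupy $2p$ distinct points. There are at most $n^p$ choices of these pairs, and at most $\nu^p$ choices of their positions after the block.

By (E), for large $K$, the block sends a specified element of $\Omega_{2p}$ to another with probability at most
$$|\Omega_{2p}|^{-1}+(1-b)^\ell\le2(2/n)^{2p}.$$
Thus the conditional probability of creating $r/8$ pairs of $M^*$ is at most $2(4\nu/n)^p\le n^{-r/50}$. It follows that (3) has $Q$-probability at most $2^mn^{-rm/100}$.

Choose $\varepsilon$ so small that $\Lambda\le n^{rm/1000}$. Lemma 3.2 and a union bound show that, with probability at least $0.999-o(1)$, (3) fails for every member of the list. This proves the Claim.

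**Contradiction in Case 1.** List the matchings of all elements of $A\times A'$. For small $c$ there are at most $e^{2h}\le n^{rm/200}$ of them. This list contains $M_{\rm final}$, contradicting the Claim.

**Contradiction in Case 2.** Here $H=j$. Call a run on $A\times A'$ with the standard rule a *plain run*. Let $W_0$ be the plain run using the same proposals as our run.

The word $W_0$ is independent of the initial $(y,y')$. Given $W_0$, the tuples it drives are therefore independent and uniform at each step. By hypergeometric tail bounds, the extra conditions on created and destroyed pairs fail somewhere with probability $O(me^{-\Omega(r)})=o(1)$. So our run has word $W_0$ with probability $1-o(1)$.

Take $N=\lceil1000e^{2h}\rceil$ further independent plain runs $W_1,\dots,W_N$ from the same $(A,A',x,x')$. List the final matchings that their words produce from the initial $(y,y')$. For small $c$, this list is short enough for the Claim.

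Call a plain run *good* if it satisfies $\mathcal G$. At most $e^{2h}$ good runs have an endpoint shared with no other good run. By exchangeability, with probability at least $0.998$, the run $W_0$ is good and shares its endpoint with a good run $W_u$, $u\ge1$. Take the first such $u$.

Put $\zeta=\beta/10^4$. Two permutations differing at more than $\zeta n$ points agree on a uniform $j$-tuple with probability at most $e^{-\zeta j}$. Use Lemma 3.2, the density bounds on $x,x'$, and a union bound over $u$. The probability that $W_0$ and $W_u$ differ at more than $\zeta n$ points, under $Z$ or under $Z'$, is at most
$$2N\Lambda^2e^he^{-\zeta j}=o(1),$$
provided $c$ and $\varepsilon$ are small enough.

Outside this event, the permutations $\Delta_i=W_i(Z')^{-1}W_i(Z)$, for $i=0,u$, differ at no more than $2\zeta n$ points. The final matching of $W_i$ is
$$M_i=\{(l,l'):\Delta_iy_l=y'_{l'}\},$$
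where $y,y'$ denote the initial tuples. These are independent of all the plain runs. So the conditional mean of $|M_0\setminus M_u|$ is at most $2\zeta\theta^2n\le3\cdot10^{-4}rm$.

By Markov's inequality, $|M_{\rm final}\setminus M_u|\le rm/100$ with probability greater than $0.9$. This contradicts the Claim. ∎

**Corollary 5.2.** *The function $c\max(j,\delta j\log n)$ is attainable for $n^{0.94}\le j\le n$.*

*Proof.* Choose at least $\sqrt n$ involutions $\sigma_u$ with disjoint supports of size $\nu/2$. For uniform $z$, the permutations $z\sigma_u$ are pairwise neighbours, and each is uniform. At a given size, at most one of the tuples $(S,z\sigma_u)$ has a trap. So $(S,z)$ has one with probability at most $n^{-1/2}$.

Take a union bound over the $O(\log n)$ sizes $2^i\lceil n^{0.94}\rceil\le n$, and use monotonicity in $j$. ∎

## 6. Proof of Theorem 3

In this section $j\ge n^{0.95}$ and $j'=\lceil j/3\rceil$.

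**Lemma 6.1.** *Let $\phi$ be a uniform bijection between two sets of size $N$, and let $\pi$ be a fixed map on its range. Take pairs $(u_l,v_l)$, $l\le r$, in its domain, with $u_l\ne v_l$, the $u_l$ distinct, and the $v_l$ distinct. Then*
$$\mathbb P\big(\phi(u_l)=\pi\phi(v_l)\text{ for all }l\big)\le(N/3)^{-\lfloor r/3\rfloor}.$$

*Proof.* Each pair meets at most two others, so we can choose $\lfloor r/3\rfloor$ disjoint pairs. For each, reveal $\phi(v_l)$ and then $\phi(u_l)$. The latter is uniform on at least $N/3$ points. ∎

We first gain an arbitrary constant factor.

**Proposition 6.2.** *For every constant $K$, the function $\min(Kj\log(1/\delta),\,cj\log n)$ is attainable for $\delta\le(\log n)^{-1/2}$.*

*Proof.* Corollaries 4.2 and 5.2 supply the hypothesis of Proposition 4.1 throughout its range. So $h_0=aj\log(1/\delta)$ is attainable at size $j'$, for some constant $a\in(0,1)$. Choose $\ell=\lceil Ch_0\rceil$ accordingly.

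Let $m\ge2$ be a constant, and put $H=\min(mh_0,j\log n)$. Add generators $z_1,\dots,z_m$, and use the standard rule for $z_i$ at special step $i$. Let $R$ list the outcomes, and let $\mathcal R$ require that all special steps are executed. For small $\varepsilon$, an $(\varepsilon,H/100)$-trap gives $\mathrm{Col}\ge e^{-H/20}$.

For fixed signs, the special letters $g_i$ are independent uniform permutations. Let $x_i,x_i'$ be the two tuples just before $g_i$. Given everything except $g_i$, a collision is an equation $g_ix_i=\pi g_ix_i'$ with $\pi$ fixed. If $x_i,x_i'$ differ in at least $j/3$ coordinates, Lemma 6.1 bounds its probability by $(n/3)^{-\lfloor j/9\rfloor}$.

Suppose instead that they differ in fewer than $j/3$ coordinates for every $i$. Then, for each $i<m$, the two blocks following $g_i$ agree on at least $j'$ entries of $g_ix_i$. Given the earlier steps, $g_ix_i$ is uniform, so this has conditional probability at most $2^jq_{j'}(\ell)$. Thus
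$$\mathbb E\,\mathrm{Col}\le m(n/3)^{-\lfloor j/9\rfloor}+(2^je^{-h_0})^{m-1}\le e^{-H/10}.$$
Markov's inequality and a union bound over $j$ show that $H/200$ is attainable. Take $m\ge200K/a$. ∎

The last step uses the fact that a tuple of density $\delta$ sees only a $\delta$-fraction of a generator. One generator can therefore act like $c/\delta$ independent ones.

**Proposition 6.3.** *Suppose $h_0$ is attainable at size $j'$, on a range where $h_0\ge1000j\log(e/\delta)$. Then $c\min(h_0/\delta,\ j\log n)$ is attainable at size $j$.*

*Proof.* Put
$$m=\big\lfloor10^{-6}\min(1/\delta,\ j\log n/h_0)\big\rfloor,\qquad H=mh_0,\qquad\ell=\lceil Kh_0\rceil ,$$
with $K$ large enough that $q_{j'}(\ell)\le e^{-h_0}$. If $m<100$, monotonicity in the size suffices, so assume $m\ge100$. Add one generator $z$, with the standard rule, and suppose there is an $(\varepsilon,H/100)$-trap.

*Most edges are used only once.* At each special step, record its outcome and the unordered sets occupied before and after it. We may take $I=3j\log(e/\delta)\le3h_0/1000$.

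An executed special step uses $j$ edges $(u,z(u))$. Any previously used edge has both ends in the union of the earlier recorded sets. This union has at most $2mj$ points. Apply Lemma 3.4, and apply (2) to a uniformly chosen entry of the tuple. The expected number of repeated uses is at most
$$\big(2m\delta+O(\varepsilon+K^{-1/2})\big)\,mj\le3\cdot10^{-6}mj ,$$
for large $K$ and small $\varepsilon$.

Call an edge *private* if the run uses it exactly once. The number of uses of non-private edges is at most twice the number of repeated uses. Call a special step *good* if it is executed and at least $0.99j$ of its edges are private. The records determine which steps are good.

Let $R$ be the whole sequence of records, and let $\mathcal R$ require at least $3m/4$ good steps. By Markov's inequality, $\mathcal R$ has probability at least $0.9$. There are $N\le e^{3H/1000}$ possible values of $R$. For small $\varepsilon$, Lemma 3.3 gives $\mathrm{Col}\ge e^{-H/10}$.

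*The mean of* Col. We divide the collisions into two kinds.

First suppose that, just before some good step $i$, the two tuples differ in at least $j/3$ coordinates. Fix the common record, the index $i$, the starting tuple and the blocks. The record constrains $z$ only by prescribing the images of certain sets, one set for each executed step.

Condition also on all edges of $z$ except the private edges of step $i$. Those private edges then form a uniform bijection between two sets of size at least $0.99j$. Both words occupy the same recorded sets, so neither uses these edges at another step. The tuples before step $i$, and the maps following it, are therefore determined.

At least $0.3j$ of the differing coordinates have both entries on private edges. Lemma 6.1 bounds the collision probability by $(0.33j)^{-\lfloor j/10\rfloor}\le n^{-j/20}$. So collisions of this kind contribute at most $mNn^{-j/20}\le e^{-H}$.

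In any other collision, the tuples differ in fewer than $j/3$ coordinates before every good step. At least $m/2-1$ blocks lie between two good steps. At each such block, the two words' permutations agree on at least $j'$ points. For one block this has probability at most
$$\binom n{j'}q_{j'}(\ell)\le e^{-0.99h_0}.$$
Blocks are independent under $Q$. So these collisions contribute at most $2^me^{-0.99h_0(m/2-1)}\le e^{-0.4H}$.

Hence $\mathbb E\,\mathrm{Col}\le e^{-H/3}$. Markov's inequality and a union bound over $j$ finish the proof. ∎

*Proof of Theorem 3.* Corollary 4.2 covers $j\le n^{0.95}$.

Suppose $\delta\ge(\log n)^{-1/2}$. By Corollary 5.2, $h_0=c\delta j\log n$ is attainable at size $j'$. This exceeds $1000j\log(e/\delta)$, so Proposition 6.3 gives $cj\log n$.

Finally suppose $j>n^{0.95}$ and $\delta<(\log n)^{-1/2}$. By Proposition 6.2, or by Corollary 4.2 if $j'\le n^{0.95}$, the function
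$$\min\big(1000j\log(e/\delta),\ cj\log n\big)$$
is attainable at size $j'$. Wherever the second term is smaller, we are done. Elsewhere apply Proposition 6.3. Thus $c\min(j/\delta,j\log n)$ is attainable throughout this range.

Since $cj/\delta\ge1000j\log(e/\delta)$ for large $n$, the same argument applies a second time. It gives $c\min(j/\delta^2,j\log n)=cj\log n$. ∎

This completes the proof of Theorem 1.

## 7. Proof of Theorem 2

We refine the use of Schur's lemma in Proposition 2.1 with moving spectral thresholds, reminiscent of the barriers in [2]. Assume $\varepsilon<1$, and put $\beta=\varepsilon/10$. Constants may now depend on $\varepsilon$. We show that, for $k\ge C\log\log|G|$, the failure probability is at most
$$2\sum_{\rho\ne1}(1+\dim\rho)^{-ck}+2\kappa e^{-ck^2},\tag{4}$$
where the sum is over nontrivial irreducible representations.

Fix such a $\rho$, of dimension $D$, and a sign. Put $Y_i=\pm(\rho(s_i)+\rho(s_i)^*)/2$ and $H_i=Y_1+\dots+Y_i$. Let $\tau=\operatorname{tr}/D$, and let $N(H,a)$ be the proportion of eigenvalues of $H$ above $a$.

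**A deterministic inequality.** If $H,Y$ are Hermitian, $\|Y\|\le1$ and $\Pi=\mathbf 1_{H>a-1/\beta}$, then
$$N(H+Y,a+3\beta)\le N(H,a)+\beta^{-2}\tau(\Pi Y\Pi Y).\tag{5}$$

Indeed, let $v$ be a unit vector and $y=\|(1-\Pi)v\|$. The quadratic form of $\min(H,a)+Y-\Pi Y\Pi$ at $v$ is at most $a-y^2/\beta+2y+y^2\le a+2\beta$. The matrix $H-\min(H,a)$ has rank $DN(H,a)$. The matrix $\Pi Y\Pi$ is the sum of one of norm at most $\beta$ and one of rank at most $\beta^{-2}\operatorname{tr}(\Pi Y\Pi Y)$. Min–max now gives (5).

**A starting estimate.** Let $\omega_i=e^{\beta H_i}/\operatorname{tr}e^{\beta H_i}$ and $M_i=\sum_{l\le i}\operatorname{tr}(\omega_{l-1}Y_l)$. The Golden–Thompson inequality and $e^{\beta Y}\le1+\beta Y+\beta^2$ give
$$\log\tau(e^{\beta H_i})\le\beta M_i+\beta^2k .$$
By Schur orthogonality, $M_i$ is a martingale with increments bounded by 1 and conditional variances at most $1/D$. Freedman's inequality [7] gives
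$$\mathbb P\big(\max_iM_i>\beta k\big)\le(1+\beta D)^{-\beta k/2}\le(1+D)^{-ck}.$$
Outside this event, $N(H_i,3\beta k)\le x_0:=e^{-\beta^2k}$ for all $i$.

**Iteration.** Put $x_{u+1}=x_u^{5/4}$ and
$$a_{i,u}=3\beta k+3\beta i+u/\beta+B_i ,$$
where $B_i$ counts the bad steps among the first $i$. Step $i+1$ is *bad* if, for some $u\ge0$, the projection $\Pi=\mathbf 1_{H_i>a_{i,u}}$ satisfies
$$\tau(\Pi)\le x_u\qquad\text{and}\qquad\tau(\Pi Y_{i+1}\Pi Y_{i+1})>x_u^{3/2}.$$

By Schur's lemma, the last trace has conditional mean at most $\tau(\Pi)^2$. So a step is bad with conditional probability at most $\sum_u\sqrt{x_u}\le2\sqrt{x_0}$. Hence
$$\mathbb P(B_k>\beta k)\le2^k(2\sqrt{x_0})^{\beta k}\le e^{-ck^2}.$$

When the starting estimate holds, induction on $i$ gives, for every $u\ge1$,
$$N(H_i,a_{i,u})\le i\beta^{-2}x_{u-1}^{3/2}\le x_u .$$
At a bad step use $\|Y_{i+1}\|\le1$, and otherwise use (5).

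For some $u=O(\log\log|G|)$ with $u\le\beta^2k$, we have $x_u<1/D$. So $H_k$ has no eigenvalue above $7\beta k+B_k$. Summing over representations and both signs proves (4).

**The two cases.** Part 1 follows from (4) and Pyber's bound [17], which gives $\log\log|G|=O(\log\kappa)$.

For Part 2, consider an irreducible representation of $U_{p,d}$ of dimension $p^e$. Suppose the root subgroup in position $(i,j)$ acts nontrivially. It is the centre of a Heisenberg subgroup of order $p^{2(j-i-1)+1}$, which forces $e\ge j-i-1$.

So the representation factors through the first $e+1$ superdiagonals, a group of order at most $p^{d(e+1)}$. There are therefore at most $p^{d(e+1)}$ such representations. Also $\kappa\le p^{d^2}$. Both terms of (4) tend to zero when $k\ge Cd\log p$. ∎

For further background on expansion in groups, see [18].
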